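# The spectral gap and the modularity of preferential attachment graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G_n^h$ be the preferential attachment graph with $h\ge2$ edges per new vertex. We prove that the second largest and the smallest eigenvalue of simple random walk on $G_n^h$ converge in probability to $\pm2\sqrt h/(h+1)$. This is the analogue for preferential attachment of Friedman's theorem on random regular graphs. It implies that the modularity of $G_n^h$ is $\Theta(1/\sqrt h)$, as conjectured by Prokhorenkova, Prałat and Raigorodskii, and that the edge expansion is $(2\sqrt2-2)h+O(\sqrt h)$. The proof replaces the trace method by a first moment bound for a Gaussian partition function.

## 1. Introduction

We use the Bollobás–Riordan model [3], as in [14]. Start from one mini-vertex with a loop. Mini-vertex $t+1$ joins $s\le t$ with probability $\deg(s)/(2t+1)$, and joins itself with probability $1/(2t+1)$. Stop at $M=hn$ mini-vertices and merge consecutive groups of $h$. The result is a multigraph $G=G_n^h$ on $[n]$ with $M$ edges. Throughout, $h\ge 2$ is fixed, and *whp* means with probability tending to 1 as $n\to\infty$.

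Let $d_v$ be the degrees, $D=\operatorname{diag}(d_v)$, and $A$ the adjacency matrix, with loops counted twice. Let $1=\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $D^{-1}A$. For a vertex set $S$, let $e(S)$ be the number of edges inside $S$, $\operatorname{vol}(S)=\sum_{v\in S}d_v$, and $\pi(S)=\operatorname{vol}(S)/2M$. The modularity and the edge expansion are
$$\operatorname{mod}(G)=\max_{\text{partitions }\mathcal A}\sum_{S\in\mathcal A}\Big(\frac{e(S)}M-\pi(S)^2\Big),\qquad \iota(G)=\min_{1\le|S|\le n/2}\frac{e(S,S^c)}{|S|}.$$

### Previous results

*Modularity.* Prokhorenkova, Prałat and Raigorodskii [13] proved that whp $\operatorname{mod}(G)\ge c/\sqrt h$ for an absolute constant $c>0$. They conjectured that this is the true order. Rybarczyk and Sulkowska [14] proved the upper bound $O(\sqrt{\ln h/h})$, which is below 1 only for $h\ge810$. McDiarmid, Rybarczyk, Skerman and Sulkowska [11] proved the upper bound $0.92383$ for all $h\ge2$.

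*Expansion.* Mihail, Papadimitriou and Saberi [12] proved constant edge expansion for a close variant of the model. The best previous bound is $\iota(G)\ge0.03418\,h$ [11].

*Spectrum.* For loopless variants, Sly and Yang [16] showed that whp $\max(\lambda_2,|\lambda_n|)\le1-c(h)$ for some $c(h)>0$, and Kharouf [10] showed that the empirical spectral measure converges. The limit of $\lambda_2$ is known for random regular graphs by Friedman's theorem [6] (see also [5]). The corresponding question for irregular configuration models is raised in [9]. To our knowledge, the limit has not been determined for preferential attachment with any $h\ge2$.

### New results

**Theorem 1.** *Fix $h\ge2$ and let $\rho=\dfrac{2\sqrt h}{h+1}$. Then $\lambda_2\to\rho$ and $\lambda_n\to-\rho$ in probability. Moreover, for every $\varepsilon>0$ there is $c>0$ such that whp at least $cn$ eigenvalues exceed $\rho-\varepsilon$ and at least $cn$ are below $-\rho+\varepsilon$.*

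Thus $G_n^h$, which has average degree $2h$ and power-law degrees, has the same limiting spectral gap as a random $(h+1)$-regular graph.

**Corollary 2.** *There are absolute constants $c,C>0$ such that, for every $h\ge2$ and $\varepsilon>0$, whp:*

1. $\dfrac c{\sqrt h}\le\operatorname{mod}(G_n^h)\le\dfrac{2\sqrt h}{h+1}+\varepsilon$.
2. *Every nonempty proper vertex set $S$ satisfies* $\Big|\dfrac{e(S,S^c)}{2M\pi(S)\pi(S^c)}-1\Big|\le\rho+\varepsilon$.
3. $|\iota(G_n^h)-(2\sqrt2-2)h|\le C\sqrt h$.

Part 1, whose lower bound is from [13], settles the modularity conjecture. It improves the known upper bounds for every $h\ge3$. For $h=2$ the bound of [11] remains better. We do not determine the optimal constant for modularity.

### Method

We split a test function into a bounded part and a part supported on a set of small volume. Small sets are nearly forests and are easy to handle. For bounded functions, we condition on enough information to turn $G$ into a configuration model with finitely many vertex types. Theorem 3 controls the fluctuations of a function within types. The type averages lead to a one-dimensional inequality, which we prove with Legendre polynomials.

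The splitting is in the spirit of Kahn and Szemerédi [7], and uses the IMS localization formula from Schrödinger operator theory. The proof of Theorem 3 is inspired by the entropy method of Backhausz and Szegedy [1] and by the spherical integral method of Guionnet and Husson [8]. The matrix $H$ in that proof is the Bethe Hessian [15].

For a directed edge $e=v\to u$, we call $v$ the tail and $u$ the head, and write $f_e=(f_v,f_u)\in\mathbb R^2$.

## 2. An inequality for typed configuration models

Fix a finite set $\mathcal T$ of types and an integer $\Delta$. Partition $[n]$ into sets $V_\tau$, $\tau\in\mathcal T$. Give each vertex of $V_\tau$ exactly $d^+(\tau)$ out-stubs and $d^-(\tau)$ in-stubs, where $d^++d^-\le\Delta$. Fix feasible counts $N(\tau,\tau')$. The *typed configuration model* $\Gamma$ is a uniformly random matching of out-stubs to in-stubs with exactly $N(\tau,\tau')$ edges from $V_\tau$ to $V_{\tau'}$, for all $\tau,\tau'$.

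Equivalently, list $N(\tau,\tau')$ *slots* of each type $(\tau,\tau')$. For each $\tau$, assign the out-stubs of $V_\tau$ to the tail ends of type $\tau$, and the in-stubs to the head ends of type $\tau$, by independent uniform bijections.

For a function $t$ on $\mathcal T^2$, write $t_e$ for its value on the type of the edge $e$. Fix $t:\mathcal T^2\to(-1,1)$ and assume the following Kesten–Stigum type condition.

**(KS)** In every realization of $\Gamma$, for every vertex $v$ and every $\ell\ge0$, we have $\sum_P\prod_{e\in P}t_e^2\le C_0$. The sum is over self-avoiding paths $P$ of length $\ell$ starting at $v$, ignoring directions.

Put $\Sigma(t)=\begin{pmatrix}1&t\\t&1\end{pmatrix}$ and $\Sigma_e=\Sigma(t_e)$.

**Theorem 3.** *Fix $\mathcal T,\Delta,t,C_0$ and $K,\varepsilon>0$. The following holds with probability $1-o(1)$, uniformly over models satisfying (KS). For all $w\in[-K,K]^n$ with zero sum on each $V_\tau$, and all $\eta:\mathcal T^2\to[-K,K]^2$,*
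$$F(w,\eta):=\sum_vw_v^2+\sum_{e\in\Gamma}\Big[(w_e-\eta_e)^{\top}\Sigma_e^{-1}(w_e-\eta_e)-|w_e|^2\Big]\ge-\varepsilon n .$$

For example, take one type of total degree $d\ge4$, with $t=\pm(d-1)^{-1/2}$ and $\eta=0$. The theorem gives Friedman's bound $|w^\top Aw|\le2\sqrt{d-1}\,|w|^2+o(n)$ for bounded $w$ of mean zero.

*Proof.* The quantity $F/n$ is continuous in $\eta$ and $t$, uniformly in $n,\Gamma,w$. By a finite net argument we may therefore fix $\eta$. We may also replace $t$ by $\vartheta t$ with $\vartheta<1$ close to 1, so that the sums in (KS) are at most $C_0\vartheta^{2\ell}$.

**Step 1: few short cycles.** Call a type *small* if $|V_\tau|\le\sqrt n$. For fixed $r$, only $O(\sqrt n)$ vertices lie within distance $r+1$ of a vertex of small type.

Explore an $r$-ball using the slot description. This takes $O(1)$ steps. A step arriving at a type that is not small hits an already seen vertex with probability $O(n^{-1/2})$. So the expected number of vertices whose $r$-ball is not a tree is $O_r(\sqrt n)$.

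Hence there is $r_n\to\infty$ such that whp all but $n^{3/4}$ vertices have a tree as their $r_n$-ball. We work on this event in Steps 2 and 4.

**Step 2: a Gaussian field.** We construct a positive definite matrix $C=C(\Gamma)$ with $\|C\|=O(1)$ such that
$$C_{vv}=1+o(1),\quad C_{vu}=t_e+o(1)\quad\text{for all but $o(n)$ vertices $v$ and edges $e=v\to u$},\tag{1}$$
$$\log\det C=\sum_e\log(1-t_e^2)+o(n).\tag{2}$$

For $\alpha\in[0,1]$, define the symmetric matrix $H_\alpha$ by
$$x^\top H_\alpha x=|x|^2+\sum_e\big(x_e^\top\Sigma(\alpha t_e)^{-1}x_e-|x_e|^2\big).$$
For a subtree $T$ of $\Gamma$, define $H_{\alpha,T}$ in the same way using only the vertices and edges of $T$. All these matrices have norm $O(1)$.

Root $T$ and take independent standard normals $\xi_v$. Put $Y_v=\xi_v$ at the root. If $e$ joins $v$ to its parent $u$, put $Y_v=\alpha t_eY_u+\sqrt{1-\alpha^2t_e^2}\,\xi_v$. The density of $Y$ is proportional to $\exp(-\frac12y^\top H_{\alpha,T}y)$. Therefore $H_{\alpha,T}^{-1}$ has diagonal entries 1, and entry $\alpha t_e$ on each edge $e$.

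We can also write $Y=\sum_{\ell\ge0}U_\ell\xi$. Here $U_\ell(v,u)$ vanishes unless $u$ is the $\ell$-th ancestor of $v$, and is then at most the product of the $|t_e|$ along the path in absolute value. The columns of $U_\ell$ have disjoint supports, so $\|U_\ell\|\le\sqrt{C_0}\,\vartheta^\ell$. Thus $H_{\alpha,T}\succeq c_0I$, where $c_0=(1-\vartheta)^2/C_0\le1$.

Choose $\Phi\in C^1(\mathbb R)$ equal to $\log$ on $[c_0,\infty)$, and set $C=\exp(-\Phi(H_1))$. Suppose the $r_n$-ball $T$ around $v$ is a tree. For a fixed polynomial $p$ and large $n$, the $v$-th rows of $p(H_\alpha)$ and $p(H_{\alpha,T})$ agree. By Weierstrass approximation, for continuous $p$ they agree entrywise up to $o(1)$, uniformly in $\alpha$ and $v$.

Both $e^{-\Phi(x)}$ and $\Phi'(x)$ equal $1/x$ on $[c_0,\infty)$. The first fact gives (1). The second gives
$$\partial_\alpha\operatorname{tr}\Phi(H_\alpha)=\operatorname{tr}\big(\Phi'(H_\alpha)\,\partial_\alpha H_\alpha\big)=\sum_e\operatorname{tr}\big(\Sigma(\alpha t_e)\,\partial_\alpha[\Sigma(\alpha t_e)^{-1}]\big)+o(n).$$
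The last sum is $-\partial_\alpha\sum_e\log(1-\alpha^2t_e^2)$. Integrating from $H_0=I$ gives (2).

**Step 3: a first moment bound.** Fix $s\in(0,1)$. Let $\Psi_e$ be the density of $N(s\eta_e,\Sigma_e)$ with respect to $N(0,I_2)$. For $y\in\mathbb R^2$, Gaussian integration gives
$$\mathbb E_{N(sy,\Sigma_e)}\log\Psi_e=-\tfrac12\log(1-t_e^2)-\tfrac{s^2}2\big[(y-\eta_e)^\top\Sigma_e^{-1}(y-\eta_e)-|y|^2\big],\tag{3}$$
$$\mathbb E_{N(sy,I_2)}\Psi_e=\exp\big(s^2(y\cdot\eta_e+t_ey_1y_2)\big).\tag{4}$$

Partition $\mathbb R$ into finitely many intervals, called cells. Choose positive functions $\psi_e$, depending only on the type of $e$ and constant on products of cells, so that replacing $\Psi_e$ by $\psi_e$ changes (3) and (4) by at most $s^4$ for all $y\in[-K,K]^2$. It suffices to take $\psi_e=1$ outside a large square and a fine step approximation of $\Psi_e$ inside it.

For $x\in\mathbb R^n$ and $e$ of type $(\tau,\tau')$, let $z_e(x)$ be the average of $\psi_e(x_v,x_u)$ over $(v,u)\in V_\tau\times V_{\tau'}$. With $\gamma_n=N(0,I_n)$, define
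$$W(x)=\prod_{e\in\Gamma}\frac{\psi_e(x_e)}{z_e(x)},\qquad Z=\int W\,d\gamma_n .$$

We claim that $\mathbb E_\Gamma W(x)\le n^{O(1)}$, uniformly in $x$. Suppose first that each end of each slot independently picks a uniform vertex of its type. Then the expectation of $W(x)$ is exactly 1.

For fixed $x$, the value $W(x)$ depends only on the cells seen at the slot ends. Their law under $\Gamma$ is their law in the independent model, conditioned on the following event: for each type and direction, each cell appears exactly its expected number of times. For $m$ draws from $q$ cells with integer expected counts, the expected count vector is a most likely one, so it has probability at least $(m+1)^{-q}$. The conditioning event thus has probability at least $n^{-O(1)}$, which proves the claim.

By Fubini's theorem and Markov's inequality, whp $\log Z\le\sqrt n$. This event does not depend on $w$.

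**Step 4: shifting the field.** Fix $\Gamma$ satisfying the events of Steps 1 and 3. Let $w$ be as in the statement, let $\nu=N(sw,C)$, and let $X\sim\nu$. All error terms below are uniform in $w$. Jensen's inequality gives
$$\sum_e\mathbb E\log\psi_e(X_e)-\sum_e\mathbb E\log z_e(X)\le \mathrm{KL}(\nu\,\|\,\gamma_n)+\log Z.\tag{5}$$
By (1) and (2),
$$\mathrm{KL}(\nu\,\|\,\gamma_n)=\tfrac12\big(s^2|w|^2+\operatorname{tr}C-n-\log\det C\big)=\tfrac{s^2}2|w|^2-\tfrac12\sum_e\log(1-t_e^2)+o(n).$$
The functions $\log\psi_e$ are bounded. So by (1), the first sum in (5) equals the sum of the right sides of (3) at $y=w_e$, up to $O(s^4n)+o(n)$.

For the second sum, put $p_{vu}=N(\tau,\tau')/(|V_\tau||V_{\tau'}|)$ for $v\in V_\tau$, $u\in V_{\tau'}$, and let $\psi_{vu}$ be the step function of that type. Since $\log z\le z-1$,
$$\sum_e\mathbb E\log z_e(X)\le\sum_{v,u}p_{vu}\big(\mathbb E\psi_{vu}(X_v,X_u)-1\big).$$
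The matrix $(p_{vu})$ has row and column sums at most $\Delta$. So pairs containing a vertex that is exceptional in (1), or of small type, have total weight $o(n)$. The other pairs have $p_{vu}\le\Delta/\sqrt n$, while $\sum_{v,u}C_{vu}^2=O(n)$. Hence, outside pairs of total weight $o(n)$, the covariance of $(X_v,X_u)$ is $I_2+o(1)$.

We can therefore apply (4) with $y=(w_v,w_u)$ and expand the exponential. The terms of order $s^2$ sum to zero, because $w$ has zero sum on each type. Thus the second sum in (5) is at most $O(s^4n)+o(n)$.

The terms $\log(1-t_e^2)$ cancel in (5), leaving
$$\tfrac{s^2}2F(w,\eta)\ge-O(s^4n)-o(n).$$
The constant in $O(\cdot)$ depends only on $K$ and $\Delta$. Taking $s$ small proves the theorem. ∎

## 3. Chord diagrams

We use the following representation, due to Bollobás and Riordan [3]. Take a uniformly random perfect matching of $[2M]$, and call its pairs chords. Cut $[2M]$ after the $h$-th, $2h$-th, … right endpoint. Regard the $n$ resulting intervals as vertices and the chords as edges. This multigraph has the law of $G_n^h$.

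Direct each chord from its right endpoint to its left endpoint. Every vertex $v$ has out-degree $h$. We write $k_v=d_v-h$ for its in-degree, and put $x_v=\sqrt{v/n}$.

For $x\in(0,1)$, let
$$\nu_x(k)=\binom{k+h-1}{k}x^h(1-x)^k\qquad(k\ge0).$$
This is the law of a sum of $h$ independent geometric variables. Its mean is $h(1-x)/x$ and its variance is $h(1-x)/x^2$. Its size-biased version $\nu_x^*(k)\propto k\,\nu_x(k)$ is the law of 1 plus a sum of $h+1$ such variables.

Let $(X,Y)$ be uniform on $\{0<y<x<1\}$. Given $(X,Y)$, let $I\sim\nu_X$ and $J\sim\nu_Y^*$ be independent. Put $\mathsf V=(X,I)$ and $\mathsf U=(Y,J)$.

The next lemma is a one-edge version of the local limit theorem of [2]. We include a proof for our model.

**Lemma 4.** *The empirical distribution of $((x_v,k_v),(x_u,k_u))$ over the edges $v\to u$ converges weakly, in probability, to the law of $(\mathsf V,\mathsf U)$.*

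*Proof.* Generate the matching from $M$ independent pairs of independent uniform points in $[0,1]$. Each chord is then distributed as $(X,Y)$. Right endpoints have distribution function $x^2$. So by the Glivenko–Cantelli theorem, every point of vertex $v$ lies at $x_v+o(1)$, uniformly in $v$.

By the second moment method, it suffices to show that the data of two given chords converge to two independent copies of $(\mathsf V,\mathsf U)$. Condition on their endpoints $0<z_1<\dots<z_4<1$, and take windows of radius $r/M$ around these points.

After rescaling, the other right and left endpoints in the windows converge to independent Poisson processes with intensities $2z_i$ and $2(1-z_i)$. So, read outwards from $z_i$, the endpoints are asymptotically independent, and each is a right endpoint with probability $z_i$.

Now condition also on the chords that meet a window. The numbers of remaining right endpoints in the five gaps are multinomial, with $M-O_{\mathbb P}(1)$ trials and cell probabilities bounded below. Every nontrivial character of the first four counts modulo $h$ therefore has expectation tending to 0. Hence the numbers of right endpoints to the left of the $z_i$, modulo $h$, are asymptotically independent of each other and of the windows.

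With probability tending to 1 as $r\to\infty$, these residues and the windows determine the four in-degrees. Whatever the residue, the vertex containing a marked right endpoint contains $h$ independent geometric runs of left endpoints. The vertex containing a marked left endpoint contains that point and $h+1$ such runs. These are the laws $\nu_{z_i}$ and $\nu^*_{z_i}$. ∎

**Lemma 5.** *For every $\delta\in(0,1)$ there is $\varepsilon>0$ such that whp every vertex set $S$ with $\operatorname{vol}(S)\le\varepsilon M$ satisfies $e(S)\le|S|+\delta\operatorname{vol}(S)$.*

*Proof.* A set of $s$ vertices with volume $m$ is a union of $s$ disjoint intervals of $[2M]$ of total length $m$. There are at most $2^m(2M)^s/s!$ such unions.

Let $m\le\delta M/2$ and $j=\lceil s+\delta m\rceil$. A fixed set of $m$ points contains $j$ chords with probability at most
$$\frac{(m^2/2)^j}{j!\,M^j}\le\Big(\frac{2m}{\delta M}\Big)^{s+\delta m}.$$
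Summing over $s$, the probability of a violation with volume $m$ is at most
$$\Big[2e^{4/\delta}\Big(\frac{2m}{\delta M}\Big)^{\delta}\Big]^m.$$
For small $\varepsilon$, the bracket is at most $1/2$ for all $m\le\varepsilon M$, and it tends to 0 for fixed $m$. So the sum over $m$ is $o(1)$. ∎

Fix integers $L$ and $\Delta$. The *bin* of $v$ is $\lceil Lx_v\rceil$. An edge is *frozen* if its ends lie in the same bin, or if one end has degree above $\Delta$. A vertex is *bad* if it meets a frozen edge, and *good* otherwise.

Let $\Gamma$ be the graph of unfrozen edges. The *type* of $v$ consists of its bin, $\min(d_v,\Delta+1)$, and its out-degree and in-degree in $\Gamma$. The type determines whether $v$ is good. The type of a good vertex is determined by its bin and $k_v$.

**Lemma 6.** *(a) Condition on the set of right endpoints, on the frozen chords, and on the numbers $N(\tau,\tau')$ of edges of $\Gamma$ between types. Then $\Gamma$ is a typed configuration model.*

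*(b) For every $\delta>0$ and all sufficiently large fixed $L,\Delta$, whp the bad vertices have total volume at most $\delta n$.*

*Proof.* (a) The conditioning determines the vertices, their degrees and their types. If $N(\tau,\tau')>0$, then $\tau'$ has a strictly earlier bin than $\tau$, and both types have degree at most $\Delta$. So every matching of the remaining right endpoints to the remaining left endpoints with counts $N$ gives a valid chord diagram with the same data. All these diagrams are equally likely.

(b) By Lemma 4, there is $\Delta_0$ such that whp the vertices of degree above $\Delta_0$ have volume at most $\delta n/2$. By the same lemma, for large $L,\Delta$, whp at most $\delta n/(4\Delta_0)$ edges are frozen. The bad vertices of degree at most $\Delta_0$ then have volume at most $\delta n/2$. ∎

## 4. The choice of weights

Fix a sign $\sigma\in\{\pm1\}$, and put
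$$\|f\|^2=\sum_vd_vf_v^2,\qquad\mathcal Q(f)=\rho\|f\|^2-\sigma f^\top Af=\rho\|f\|^2-2\sigma\sum_{v\to u}f_vf_u .$$
For the upper bound in Theorem 1, we must show that whp $\mathcal Q(f)\ge-o(1)\|f\|^2$ whenever $\sum d_vf_v=0$. Define
$$\theta=\frac{h-1}{(h+1)\sqrt h},\qquad\mu_k=\theta(h+k)+\frac1{\sqrt h},\qquad a=\frac1{\mu_1},\qquad b=\frac1{\mu_0},\qquad\kappa=1-ab .$$
Then
$$\mu_1=\sqrt h,\qquad\mu_0=\frac{h^2+1}{(h+1)\sqrt h}>1,\qquad\kappa=\frac{h(h-1)}{h^2+1}.$$

We have $\rho(h+k)=\kappa\mu_k+ha+kb$ for all $k$. Indeed, both sides equal $2\sqrt h$ at $k=1$, and $\kappa\theta+b=\rho$. Therefore
$$\mathcal Q(f)=\kappa\sum_v\mu_{k_v}f_v^2+\sum_{v\to u}\big(af_v^2+bf_u^2-2\sigma f_vf_u\big).\tag{6}$$

Consider an edge $e$ whose tail has in-degree $k$ and whose head has in-degree $j$. Necessarily $j\ge1$. Define
$$\Lambda_e=\begin{pmatrix}\sqrt{\kappa\mu_k}&0\\0&\sqrt{\kappa\mu_j}\end{pmatrix},\qquad Q_e=\begin{pmatrix}a+\kappa\mu_k&-\sigma\\-\sigma&b+\kappa\mu_j\end{pmatrix},\qquad Q_*=\begin{pmatrix}\mu_0&-\sigma\\-\sigma&\mu_1\end{pmatrix}.$$
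The matrix $Q_*$ is $Q_e$ at $(k,j)=(0,1)$, and $\det Q_*=\kappa\mu_0\mu_1$. So $Q_e\succeq Q_*\succ0$. Finally, set
$$t_e=\frac{\sigma\omega_e}{\sqrt{\mu_k\mu_j}},\qquad\omega_e=\begin{cases}9/10&\text{if }h=2,\ k\ge1,\ j\ge2,\\1&\text{otherwise.}\end{cases}$$

**Lemma 7.** *(a) $\Lambda_e\Sigma(t_e)^{-1}\Lambda_e\preceq Q_e$.*

*(b) In every realization of $G$, the weights $t_e$ satisfy the bound in (KS) with $C_0=4/\theta$.*

*Proof.* (a) Write $\omega=\omega_e$, $y=\mu_0/\mu_k$ and $z=\mu_1/\mu_j$, so that $y,z\in(0,1]$. Put $q=1-t_e^2=1-ab\omega^2yz\ge\kappa$. Then
$$q\big(Q_e-\Lambda_e\Sigma(t_e)^{-1}\Lambda_e\big)=\begin{pmatrix}a(q-\kappa\omega^2z)&-\sigma(q-\kappa\omega)\\-\sigma(q-\kappa\omega)&b(q-\kappa\omega^2y)\end{pmatrix}.$$
The diagonal entries are nonnegative, and the determinant equals
$$\kappa q\,\big[ab\,\omega^2(1-y)(1-z)-(1-\omega)^2\big].$$
This is nonnegative when $\omega=1$. In the remaining case, $\mu_k=(k+5)/\sqrt{18}$, and
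$$ab(1-y)(1-z)\ge\tfrac35\cdot\tfrac16\cdot\tfrac17=\tfrac1{70}>\tfrac1{81}=(1-\omega)^2/\omega^2.$$

(b) We give each stub $s$ of $G$ a value $\phi(s)\in[\frac12,2]$. For a stub $s$ at a vertex of in-degree $k$, let $\phi^*(s)$ be $\mu_k^{-2}$ times the sum of $\phi$ over the other stubs at that vertex. We will arrange that
$$\omega_e^2\,\phi^*(s')\le\phi(s)\quad\text{whenever $s,s'$ are the two stubs of an edge $e$, in either order.}\tag{7}$$

Given (7), consider the non-backtracking walks $v_0,e_1,v_1,\dots,e_\ell,v_\ell$ that leave $v_0$ by a given stub. Iterating (7) shows that the sum of $\prod_{0<i<\ell}\omega_{e_i}^2\mu_{k_{v_i}}^{-2}$ over these walks is at most 4. The product $\prod_it_{e_i}^2$ is at most $1/\mu_{k_{v_0}}$ times this product. Since $d_v/\mu_{k_v}\le1/\theta$, part (b) follows. It remains to choose $\phi$.

*Case $h\ge3$.* Let $\beta=2(h-1)/(h+1)$, so $1\le\beta\le h-1$. Take $\phi=1$ on out-stubs and $\phi=\beta$ on in-stubs. Since $\mu_k=\sqrt h+(k-1)\theta$, we have $\mu_k^2\ge h+(k-1)\beta$. This says that $\phi^*\le1$ on in-stubs. On out-stubs $\phi^*\le\beta$, because
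$$\beta\mu_k^2-(h-1+k\beta)\ge(\beta-1)(h-1-\beta+k\beta)\ge0 .$$

*Case $h=2$.* On out-stubs take $\phi=10/9$ if $k=0$, and $\phi=1$ otherwise. On in-stubs take $\phi=1$ if $k=1$, and $\phi=5/6$ otherwise. Then $\phi^*$ takes these values:

| | $k=0$ | $k=1$ | $k\ge2$ |
|---|---|---|---|
| out-stub | $4/5$ | $1$ | $(18+15k)/(k+5)^2\le1$ |
| in-stub | none | $1$ | $(21+15k)/(k+5)^2\le10/9$ |

Now (7) is immediate if the tail has in-degree 0 or the head has in-degree 1. On all other edges $\omega_e^2=0.81$, and (7) follows from $0.81\cdot\frac{10}9\le1$ and $0.81\le\frac56$. ∎

## 5. The inequality for type averages

For real $c,y,z$, define
$$B_c(y,z)=(\theta+h^{-3/2})y^2+\theta z^2-2\sigma(y+c)(z-c)-(\mu_0+\mu_1)c^2 .$$

**Lemma 8.** *Let $g(x,k)$ be bounded and measurable, with $\mathbb E[g(\mathsf V)+g(\mathsf U)]=0$. Then $\mathbb E B_c(g(\mathsf V),g(\mathsf U))\ge0$ for some $c$ with $|c|=O_h(\|g\|_\infty)$.*

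*Proof.* Let $g_0(x)$ and $g_1(x)$ be the means of $g(x,\cdot)$ under $\nu_x$ and $\nu_x^*$. Put
$$p=xg_0+(1-x)g_1,\qquad r=g_1-g_0,$$
so that $g_0=p-(1-x)r$ and $g_1=p+xr$. All integrals below are over $[0,1]$.

The variables $X$ and $Y$ have densities $2x$ and $2(1-x)$, so $\int p=0$. Let $P(x)=\int_0^xp$, and let $R$ be the primitive of $r$ with $\int R=0$. Let $p_j,R_j$ $(j\ge1)$ be the coefficients of $p,R$ in the orthonormal Legendre basis of $L^2[0,1]$, whose linear element is $\sqrt3(2x-1)$.

*The square terms.* We have $r=\operatorname{Cov}_{\nu_x}(g,k)/\mathbb E_{\nu_x}k$. By Cauchy–Schwarz, $\operatorname{Var}_{\nu_x}g\ge h(1-x)r^2$. We also have $xg_0^2+(1-x)g_1^2=p^2+x(1-x)r^2$ and $\theta+h(\theta+h^{-3/2})=\sqrt h$. Hence
$$\tfrac12\mathbb E\big[(\theta+h^{-3/2})g(\mathsf V)^2+\theta g(\mathsf U)^2\big]\ge\int\big(\theta p^2+\sqrt h\,x(1-x)r^2\big)\ge\sum_{j\ge1}\big(\theta p_j^2+\sqrt h\,j(j+1)R_j^2\big).$$
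The last step uses that the Legendre polynomials are eigenfunctions of $-\frac d{dx}x(1-x)\frac d{dx}$ with eigenvalues $j(j+1)$.

*The product term.* Expanding $2\iint_{y<x}g_0(x)g_1(y)$ and using $P(0)=P(1)=0$ gives
$$\mathbb E[g(\mathsf V)g(\mathsf U)]=-2\int Pr-2\iint_{y<x}y(1-x)r(x)r(y)=2\int pR-\int R^2 .$$

*The terms containing $c$.* Integration by parts gives
$$m:=\mathbb Eg(\mathsf V)=\int2xg_0=\int(2x-1)(p-2R)=\frac{p_1-2R_1}{\sqrt3}.$$
The terms of $\mathbb EB_c$ containing $c$ are $4\sigma mc-(\mu_0+\mu_1-2\sigma)c^2$. Since $\mu_0+\mu_1=2\sqrt h-\theta>2$, they are maximized at some $c=O_h(\|g\|_\infty)$. The maximum is $2\zeta(p_1-2R_1)^2$, where
$$\zeta=\frac2{3(2\sqrt h-\theta-2\sigma)}>0 .$$

For this $c$ we obtain
$$\tfrac12\mathbb EB_c\ge\zeta(p_1-2R_1)^2+\sum_{j\ge1}\Big[\theta p_j^2-2\sigma p_jR_j+\big(\sqrt h\,j(j+1)+\sigma\big)R_j^2\Big].$$
Note that $\theta\sqrt h=\frac{h-1}{h+1}\ge\frac13$. Each term with $j\ge2$ is nonnegative, because $\theta(6\sqrt h-1)\ge5\theta\sqrt h>1$.

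The remaining form in $(p_1,R_1)$ has a positive $p_1^2$ coefficient, and its determinant is
$$\theta(2\sqrt h+\sigma)+\frac23\cdot\frac{2\sqrt h+4\theta-3\sigma}{2\sqrt h-\theta-2\sigma}-1 .$$
This is nonnegative in each case:

- If $\sigma=-1$, the first term is at least $\frac13$ and the second is at least $\frac23$.
- If $\sigma=1$ and $h\ge3$, the first term is at least 1 and the second is positive.
- If $\sigma=1$ and $h=2$, then $\theta=1/\sqrt{18}>1/5$, so both terms are at least $\frac23$. ∎

## 6. The upper bound in Theorem 1

**Proposition 9 (bounded functions).** *For all $K,\varepsilon>0$, whp every $f\in[-K,K]^n$ with $\sum d_vf_v=0$ satisfies $\mathcal Q(f)\ge-\varepsilon n$.*

*Proof.* Let $\delta\in(0,1)$ and choose $L,\Delta$ by Lemma 6(b). Constants in $O(\cdot)$ below depend only on $h$ and $K$.

Set $f$ to zero on the bad vertices. This changes $\mathcal Q(f)$ and $\sum d_vf_v$ by $O(\delta n)$. Write the new function as $f=g+w$, where $g$ is constant on each type and $w$ has zero sum on each type. Both $g$ and $w$ vanish on bad vertices, hence at both ends of every frozen edge. All edge sums below are over $\Gamma$.

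By Lemmas 6(a) and 7(b), Theorem 3 applies conditionally to $\Gamma$ with the weights $t_e$. (Put $t=0$ on pairs of types that cannot carry an edge.) Apply it to the vector $(\sqrt{\kappa\mu_{k_v}}\,w_v)_v$ and the shifts $\Lambda_e\eta_e$. By Lemma 7(a) and (6), whp
$$\mathcal Q(w)-2\sum_e\eta_e^\top Q_ew_e+\sum_e\eta_e^\top Q_e\eta_e\ge-o(n).\tag{8}$$
This holds simultaneously for all our $w$ and all $\eta:\mathcal T^2\to\mathbb R^2$ in any fixed bounded set.

For $c=O(1)$ and $e=v\to u$, put
$$\xi_e=Q_*g_e-\kappa\big(\mu_0(g_v+c),\ \mu_1(g_u-c)\big).$$
This depends only on the type of $e$. Taking $\eta_e=-Q_e^{-1}\xi_e$ in (8), and using $Q_e^{-1}\preceq Q_*^{-1}$, gives
$$\mathcal Q(w)+2\sum_e\xi_e\cdot w_e\ge-\sum_e\xi_e^\top Q_*^{-1}\xi_e-o(n).\tag{9}$$

The first coordinate of $\xi_e$ is $-\sigma g_u$ plus a function of the type of $v$. The second is $-\sigma g_v$ plus a function of the type of $u$. Since $w$ has zero sum on each type, these added functions contribute nothing to $\sum_e\xi_e\cdot w_e$. For the same reason, $\sum d_vg_vw_v=0$. Therefore
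$$\mathcal Q(f)=\mathcal Q(g)+\mathcal Q(w)+2\sum_e\xi_e\cdot w_e.\tag{10}$$

Using $\det Q_*=\kappa\mu_0\mu_1$, a direct expansion gives
$$\xi_e^\top Q_*^{-1}\xi_e=ag_v^2+bg_u^2-2\sigma g_vg_u+\kappa\big[(\mu_0+\mu_1)c^2+2\sigma(g_v+c)(g_u-c)\big].$$
Also $\sum_v\mu_{k_v}g_v^2=\sum_{v\to u}[(\theta+h^{-3/2})g_v^2+\theta g_u^2]$. Combining these identities with (6), (9) and (10), we get
$$\mathcal Q(f)\ge\kappa\sum_{v\to u}B_c(g_v,g_u)-o(n),\tag{11}$$
uniformly over $f$ and $c=O(1)$.

On good vertices, $g_v=\hat g(x_v,k_v)$ for a function $\hat g$ that is bounded by $K$, depends on $x$ only through its bin, and vanishes for $k>\Delta$. Such functions involve only finitely many classes, so Lemma 4 applies to all of them simultaneously. It gives
$$\frac1M\sum_{v\to u}B_c(g_v,g_u)=\mathbb EB_c(\hat g(\mathsf V),\hat g(\mathsf U))+O(\delta),\qquad\mathbb E[\hat g(\mathsf V)+\hat g(\mathsf U)]=O(\delta).$$
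The second estimate uses $\sum d_vg_v=\sum d_vf_v=O(\delta n)$.

Subtract a constant of size $O(\delta)$ from $\hat g$ so that Lemma 8 applies, and take the value of $c$ it provides. Then (11) gives $\mathcal Q(f)\ge-O(\delta n)$. Finally, choose $\delta$ small. ∎

**Proposition 10 (small support).** *For every $\delta\in(0,1)$ there is $\varepsilon>0$ such that whp every $f$ whose support has volume at most $\varepsilon M$ satisfies $\mathcal Q(f)\ge-\delta\sqrt h\,\|f\|^2$.*

*Proof.* Let $S$ be the support. By Lemma 5, every $U\subseteq S$ spans at most $\sum_{v\in U}(1+\delta d_v)$ edges. By the fractional form of Hall's theorem, each edge inside $S$ can be split between its ends so that each $v$ receives total mass at most $1+\delta d_v$.

In (6), edges not inside $S$ contribute nonnegative terms. For any edge $v\to u$, completing the square gives
$$af_v^2+bf_u^2-2\sigma f_vf_u\ge\max\big(-\kappa\mu_0f_v^2,\ -\kappa\mu_1f_u^2\big).$$
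Since $k_u\ge1$, this is at least $-\kappa\min(\mu_{k_z},\mu_1)f_z^2$ for either end $z$. Averaging these bounds according to the splitting gives
$$\mathcal Q(f)\ge\kappa\sum_v\big[\mu_{k_v}-(1+\delta d_v)\min(\mu_{k_v},\mu_1)\big]f_v^2\ge-\delta\mu_1\|f\|^2 .\qquad∎$$

**Combining the two cases.** Fix $\delta\in(0,1)$. Take $\varepsilon$ from Proposition 10, and choose $K_0$ with $K_0^{-2}\le\min(\varepsilon,\delta)$. Let $f$ satisfy $\sum d_vf_v=0$ and $\|f\|^2=M$. Define
$$\varphi_v=\min\Big(\frac\pi2,\ \delta\log^+\frac{|f_v|}{K_0}\Big),\qquad f'_v=f_v\cos\varphi_v,\qquad f''_v=f_v\sin\varphi_v .$$
Then
$$|\mathcal Q(f)-\mathcal Q(f')-\mathcal Q(f'')|\le2\sum_{v\to u}|f_vf_u|\big(1-\cos(\varphi_v-\varphi_u)\big)\le\delta^2\|f\|^2 .$$
Here we used $1-\cos x\le x^2/2$, and $yz\log^2(y/z)\le y^2+z^2$ for $y,z>0$.

The support of $f''$ lies in $\{|f|>K_0\}$, which has volume at most $M/K_0^2$. So Proposition 10 gives $\mathcal Q(f'')\ge-\delta\sqrt h\,M$.

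The function $f'$ is bounded by $K_0e^{\pi/(2\delta)}$. Its mean $m=\sum d_vf'_v/2M$ satisfies
$$|m|\le\frac1{2M}\sum_{|f_v|>K_0}d_v|f_v|\le\frac1{2K_0}.$$
So Proposition 9 gives
$$\mathcal Q(f')=\mathcal Q(f'-m)+2M(\rho-\sigma)m^2\ge-2\delta M.$$

Thus whp $\mathcal Q(f)\ge-(3+\sqrt h)\delta\|f\|^2$ for all such $f$. Since $\delta$ and $\sigma$ were arbitrary, $\max(\lambda_2,-\lambda_n)\le\rho+o_{\mathbb P}(1)$.

## 7. The lower bound in Theorem 1

Fix $\ell\ge1$. We find linearly many complete $h$-ary trees of depth $\ell$ in which every vertex has in-degree 1 in $G$.

**A chain of types.** Let $\delta>0$ be small. Take $L,\Delta$ as in Lemma 6(b), with $L$ a multiple of $4(\ell+1)$, and consider the bins inside $(\frac14,\frac34]$. By Lemma 4, there is $c_1=c_1(h)>0$ such that whp every two of these bins are joined by at least $2c_1n/L^2$ edges whose ends both have in-degree 1.

Call a pair of bins *poor* if fewer than $c_1n/L^2$ of these edges have both ends good. At most $\delta L^2/c_1$ pairs are poor.

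Split these bins into $\ell+1$ equal consecutive blocks, and choose one bin uniformly from each block. The probability that some consecutive chosen pair is poor is at most $\ell(2\ell+2)^2\delta/c_1$, which is less than 1 for small $\delta$.

Hence whp there are good types $\tau_0,\dots,\tau_\ell$, each of in-degree 1, with strictly decreasing bins and with $N(\tau_i,\tau_{i+1})\ge c_2n$, where $c_2=c_1/L^2$. This event is determined by the data in Lemma 6(a), on which we now condition.

**Growing the trees.** Perform $\lfloor c_3n\rfloor$ trials in the slot description. In each trial, take a new vertex of type $\tau_0$ and reveal its out-edges, then those of their heads, and so on to depth $\ell$. Declare failure as soon as an edge from type $\tau_i$ does not lead to type $\tau_{i+1}$. Vertices of these types have only one in-stub, so none is reached twice.

If $c_3$ is small, there are enough roots, and fewer than $c_2n/2$ slots are ever revealed. Each revealed out-stub therefore lands in a slot of the desired type with conditional probability at least $c_2/(2h)$. So each trial succeeds with conditional probability bounded below, and whp at least $cn$ trials succeed, for some $c>0$.

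The successful trials give disjoint trees, all of whose vertices have degree $h+1$ in $G$. No further edge joins two vertices of these trees. Indeed, the only in-edge of a non-root comes from its parent, and the only in-edge of a root comes from a later bin.

**Test functions.** On one such tree, put $f=\sigma^ih^{-i/2}$ on level $i$, and put $f=0$ elsewhere. Then $\|f\|^2=(h+1)(\ell+1)$ and $\sigma f^\top Af=2\ell\sqrt h$. The ratio is $\rho\,\ell/(\ell+1)$.

The same ratio holds for every nonzero vector in the span of these functions, which has dimension at least $cn$. Taking $\ell$ large and applying the min–max principle, for both signs $\sigma$, completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 2

Let $\lambda=\max(\lambda_2,-\lambda_n)$. Applying $|f^\top Af|\le\lambda\|f\|^2$ to $f=\mathbf 1_S-\pi(S)$ gives
$$\Big|\frac{e(S)}M-\pi(S)^2\Big|\le\lambda\,\pi(S)\pi(S^c).$$
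Summing over the parts of a partition gives $\operatorname{mod}(G)\le\lambda$. Together with Theorem 1 and the lower bound of [13], this proves part 1. Part 2 follows from the same inequality, since $e(S,S^c)=\operatorname{vol}(S)-2e(S)$.

For the upper bound in part 3, let $S$ consist of the youngest $\lfloor n/2\rfloor$ vertices. By Lemma 4, $\pi(S)\to1-1/\sqrt2$. Part 2 then gives $\iota(G)\le(2\sqrt2-2)h+O(\sqrt h)$.

For the lower bound, Lemma 4 recovers the degree law of [4]: the proportion of vertices of degree at least $d\ge h$ tends to $h(h+1)/(d(d+1))$. It also shows that the share of the volume carried by degrees above $d$ tends to 0 as $d\to\infty$. So whp, uniformly over sets with $|S|=sn$,
$$\operatorname{vol}(S)\le n\int_0^s\sqrt{h(h+1)/y}\,dy+o(n)=2n\sqrt{h(h+1)s}+o(n).$$
Applying this to $S$ and to $S^c$ gives
$$1-\sqrt{1-s}-\frac1h\le\pi(S)\le\sqrt s+\frac1h .$$

For $s\le\frac12$, the concave function $y(1-y)$ is at least $(\sqrt2-1)s$ at both $y=1-\sqrt{1-s}$ and $y=\sqrt s$. It is also 1-Lipschitz on $[0,1]$. Hence $\pi(S)\pi(S^c)\ge(\sqrt2-1)s-1/h$. If $\frac1{100}\le s\le\frac12$, part 2 now gives
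$$\frac{e(S,S^c)}{|S|}\ge(2\sqrt2-2)h-O(\sqrt h).$$
If $s<\frac1{100}$, we use $\operatorname{vol}(S)\ge h|S|$ instead, and obtain $e(S,S^c)/|S|\ge(1-\lambda)(0.9h-1)$. This suffices because $0.9>2\sqrt2-2$. ∎
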